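\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\kb}{{\overline k}}
\newcommand{\m}{\mathfrak m}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{On the invariant subvarieties of a foliation over a number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
S.~C.~Coutinho and J.~V.~Pereira showed that a very general foliation by curves of high degree on a smooth complex projective variety leaves no proper subvariety of positive dimension invariant. Their argument discards countably many closed subsets of the parameter space, so it gives no foliation defined over a number field. We prove their theorem over an arbitrary field of characteristic $0$, with an exceptional set that is thin in the sense of Serre. As an application, we show that for $n,d\geqslant 2$, almost every system $y'=v(y)$ of $n$ polynomial equations of degree $d$ with integer coefficients is strongly minimal, and that its distinct non-constant solutions are algebraically independent. The proofs use the Galois action on the eigenlines at the singular points to replace an invariant subvariety of unknown dimension and degree by a curve of bounded degree.
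\end{abstract}

\maketitle

\section{Introduction}

We fix a field $k$ of characteristic $0$, a smooth geometrically connected projective $k$-variety $X$ of dimension $n$, and a line bundle $L$ on $X$. A section $\sigma$ of $T_X\otimes L$ is given locally by a vector field, up to a unit, and so defines a foliation by curves. A closed subvariety is \emph{invariant} if its ideal is preserved by these vector fields. Obvious examples are $X$ itself and the points where $\sigma$ vanishes. We call an irreducible invariant subvariety $W$ \emph{non-trivial} if $0<\dim W<n$.

J.-P.~Jouanolou \cite{Jou} proved that a very general foliation of degree $d\geqslant2$ on the complex projective plane has no invariant curve. A.~Lins Neto and M.~G.~Soares \cite{LS} excluded invariant curves on $\PP^n$. The general statement is the following \cite{CP}.

\begin{thm}[Coutinho--Pereira]\label{thm.cp}
Suppose $k=\C$ and $n\geqslant 2$, and let $A$ be an ample line bundle on $X$. If $m$ is large, then a very general section of $T_X\otimes A^{m}$ has no non-trivial invariant subvariety.
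\end{thm}

Here ``very general'' means outside countably many proper closed subsets, one for each Hilbert polynomial. If $X$ is defined over a number field, these subsets could a priori contain every algebraic point of the parameter space. Examples with rational coefficients are known on $\PP^2$ (see \cite{Jou,CM}), and for invariant hypersurfaces in some higher-dimensional projective spaces (see \cite{MMNS}). To our knowledge, the following has remained open.

\begin{question}\label{q.main}
Does every smooth projective variety of dimension $\geqslant 2$ over a number field carry a foliation by curves, defined over that field or at least over $\overline\Q$, with no non-trivial invariant subvariety?
\end{question}

The first theorem of this paper gives a positive answer, and shows that the exceptions are rare. Thin sets are recalled in Section~\ref{sect.notation}.

\begin{thm}\label{thm.main}
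Suppose $n\geqslant2$, and let $A$ be an ample line bundle on $X$. There is an integer $m_0$ such that the following hold for all $m\geqslant m_0$, with $V=H^0(X,T_X\otimes A^m)$.
\begin{enumerate}
\item[(a)] For every $\sigma$ outside a thin subset of $V$ and every algebraically closed field $K\supset k$, the variety $X_K$ has no non-trivial $\sigma$-invariant subvariety.
\item[(b)] The sections $\sigma\in V$ with this property are Zariski dense. In particular, they exist.
\end{enumerate}
For $X=\PP^n$ and $A=\OO(1)$ one may take $m_0=1$.
\end{thm}

The same difficulty with countable fields arises in the model theory of differential equations. B.~Poizat \cite{Poi} expected sufficiently general non-linear differential equations to be strongly minimal. M.~DeVilbiss and J.~Freitag \cite{DF} confirmed this for scalar equations of high degree with differentially independent coefficients. R.~Jaoui \cite{Jao} proved that a polynomial vector field of degree $d\geqslant 2$ on $\A^n$, $n\geqslant2$, is strongly minimal and geometrically trivial if its coefficients are algebraically independent over $\Q$. The second theorem removes the need for transcendental coefficients, and rules out all algebraic relations between distinct non-constant solutions.

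\begin{thm}\label{thm.ode}
Let $n,d\geqslant 2$, and let $V_{n,d}$ be the space of polynomial vector fields of degree $\leqslant d$ on $\A^n_k$. Every $v$ outside a thin subset of $V_{n,d}$ has the following properties. Let $(E,\delta)$ be any differential field containing $k$, with $\delta(k)=0$, and call $y\in E^n$ a solution if $\delta y=v(y)$.
\begin{enumerate}
\item[(a)] If $y$ is a solution and $F$ is a differential subfield of $E$ containing $k$, then $F(y)$ has transcendence degree $0$ or $n$ over $F$. Thus the equation is strongly minimal.
\item[(b)] Let $K$ be an algebraically closed field with $k\subset K\subset E$ and $\delta(K)=0$. If $y_1,\dots,y_r$ are distinct solutions with $\delta y_i\ne0$, then their $rn$ coordinates are algebraically independent over $K$.
\end{enumerate}
\end{thm}

Over $\Q$ this takes a concrete form.

\begin{cor}\label{cor.count}
Let $n,d\geqslant2$ and $N=n\binom{n+d}{n}$. Consider the $(2B+1)^N$ vector fields $v\in V_{n,d}$ with integer coefficients in $[-B,B]$. For all but $O(B^{N-1/2}\log B)$ of them, the coordinates of any finite set of non-constant holomorphic solutions of $y'=v(y)$ on a disc are algebraically independent over $\C(t)$.
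\end{cor}

The obstacle to proving such statements is that the degree of an invariant subvariety cannot be bounded in terms of $X$ and $L$ alone. We obtain a bound from arithmetic. By Hilbert's irreducibility theorem, the Galois group usually acts transitively on the zeros of $\sigma$ and on the orderings of the eigenlines at each zero. The conjugates of a non-trivial invariant subvariety of least dimension are then forced to form a curve that passes through every zero in every eigendirection. The degree of such a curve is a Chern number. So only curves of bounded degree have to be excluded, and this is a Zariski open matter.

Several ingredients come from earlier work. Galois transitivity on singular points was used for foliations of the plane by Coutinho and L.~Menasch\'e Schechter \cite{CM}. Index formulas are applied to invariant curves in \cite{LS}. That invariant subvarieties must contain zeros is a step in \cite{CP}. We prove the versions that we need.

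Section~\ref{sect.notation} fixes notation. Sections~\ref{sect.formal} and~\ref{sect.degree} describe invariant subvarieties locally and globally. Section~\ref{sect.galois} treats the Galois action, and Section~\ref{sect.sep} deals with curves of bounded degree. Theorem~\ref{thm.main} is proved in Section~\ref{sect.main}. Theorem~\ref{thm.ode} and its corollary are deduced from it in Sections~\ref{sect.a} and~\ref{sect.b}.

\begin{remark}
Linear vector fields show that $m_0=1$ is optimal for $\PP^n$ and that $d\geqslant2$ is needed in Theorem~\ref{thm.ode}. We make no attempt to optimize $m_0$ for other varieties.
\end{remark}

\section{Notation and conventions}\label{sect.notation}

The following notation is used in the rest of the paper.

\begin{itemize}
\item $\kb$ is an algebraic closure of $k$, and $\Gamma=\operatorname{Gal}(\kb/k)$.
\item $K$ is an algebraically closed field containing $\kb$.
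\item $V=H^0(X,T_X\otimes L)$, viewed also as an affine space over $k$.
\item $M=L\otimes\omega_X^{-1}$.
\item $\xi$ is a vector field representing $\sigma\in V$ in a local trivialization of $L$.
\end{itemize}

At a zero $p$ of $\sigma$, the linear part of $\xi$ is an endomorphism of $T_pX$, well defined up to a scalar. We write $\lambda_1,\dots,\lambda_n$ for its eigenvalues and $\tr_p$ for their sum. We say that $p$ is an \emph{independent zero} if $\lambda_1,\dots,\lambda_n$ are linearly independent over $\Q$.

We use two results of A.~Seidenberg \cite{Sei}: the irreducible components of an invariant closed subscheme, with their reduced structure, are invariant, and so is the singular locus of an invariant reduced subscheme. Note that a closed point is invariant exactly when it is a zero of $\sigma$.

A set of $k$-points of an affine space is \emph{thin} if it lies in the union of a proper closed subset and finitely many sets $\pi(Y(k))$, where $Y$ is irreducible and $\pi$ is dominant and generically finite of degree $\geqslant2$. Finite unions of thin sets are thin, as are their preimages under surjective linear maps. We need three facts from \cite[Chapter 3]{Ser}.

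\begin{enumerate}
\item[(T1)] Let $Y$ be a geometrically irreducible finite \'etale cover of a dense open subset of an affine space over $k$. Then $\Gamma$ acts transitively on the geometric fibre over every $k$-point outside a thin set.
\item[(T2)] If $k$ is finitely generated over $\Q$, the complement of a thin set is Zariski dense.
\item[(T3)] (S.~D.~Cohen) A thin subset of $\Q^N$ contains $O(B^{N-1/2}\log B)$ integer points of $[-B,B]^N$.
\end{enumerate}

\section{Preliminaries on formal invariant subvarieties}\label{sect.formal}

In order to cover Theorem~\ref{thm.ode}, we allow the field of coefficients to carry a derivation. In this section $F\supset\kb$ is an algebraically closed field with a derivation $\delta$ vanishing on $\kb$. For Theorem~\ref{thm.main} only $\delta=0$ is needed.

Let $p\in X(\kb)$ be an independent zero of $\xi$, and let $h$ be a function defined over $\kb$ near $p$ with $h(p)=0$. Let $(\widehat\OO,\m)$ be the complete local ring of $X_F$ at $p$. We extend $\xi$ to it $F$-linearly, let $\delta$ act on coefficients, and put $D=\xi+h\delta$. Part (a) below is Poincar\'e's formal linearization.

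\begin{lem}\label{lem.formal}
\begin{enumerate}
\item[(a)] There are formal coordinates $z_1,\dots,z_n$ at $p$, defined over $\kb$, with $\xi z_i=\lambda_iz_i$.
\item[(b)] Every $D$-stable ideal of $\widehat\OO$ is generated by monomials in $z_1,\dots,z_n$.
\item[(c)] An irreducible subvariety $W\subset X_F$ through $p$ whose ideal near $p$ is $D$-stable is defined over $\kb$.
\end{enumerate}
\end{lem}

\begin{proof}
Both $\xi$ and $D$ preserve $\m^j$. They induce the same $F$-linear map on $\m^j/\m^{j+1}$, with eigenvalues $\alpha\cdot\lambda$ for $\alpha\in\mathbb N^n$, $|\alpha|=j$. By hypothesis the numbers $\alpha\cdot\lambda$, $\alpha\in\mathbb N^n$, are pairwise distinct.

(a) Choose eigenvectors in $\m/\m^2$ over $\kb$. Since $\xi-\lambda_i$ is invertible on $\m^j/\m^{j+1}$ for $j\geqslant2$, they can be corrected order by order.

(b) The map $D$ is invertible on $\m^j/\m^{j+1}$ for $j\geqslant1$, and $D(F)\subset\m$. Hence every $c\in F$ has a unique lift $\tilde c\in\widehat\OO$ with $D\tilde c=0$. Every $f\in\widehat\OO$ can be written as $\sum_\alpha\tilde c_\alpha z^\alpha$, and then $Df=\sum_\alpha(\alpha\cdot\lambda)\tilde c_\alpha z^\alpha$. Suppose $f$ lies in a stable ideal $J$ and $c_\alpha\neq0$. For each $j>|\alpha|$, a suitable polynomial in $D$ with coefficients in $\kb$ sends $f$ to $\tilde c_\alpha z^\alpha$ modulo $\m^j$. As $\tilde c_\alpha$ is a unit, $z^\alpha\in\bigcap_j(J+\m^j)=J$.

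(c) By (b), a minimal prime over the completed ideal of $W$ has the form $(z_i:i\notin I)$ for some $I\subset\{1,\dots,n\}$. By flatness it contracts to the ideal of $W$. So, for an affine neighbourhood $U\subset X_\kb$ of $p$, that ideal is the kernel of
\[
F\otimes_\kb\OO(U)\longrightarrow F\otimes_\kb\kb[[z_i:i\in I]]\hookrightarrow F[[z_i:i\in I]].
\]
This kernel is defined over $\kb$.
\end{proof}

Local rings of varieties are excellent. Hence a reduced $D$-stable subscheme of pure dimension $j$ is, formally at $p$, a reduced union of $j$-dimensional coordinate subspaces. We call these its \emph{branches}. Each branch is determined by its tangent space, which is spanned by $j$ of the eigenlines.

\section{Zeros and degrees of invariant subvarieties}\label{sect.degree}

In this section we work over $K$. Cover $X$ by open sets $U_a$ carrying volume forms $\omega_a$ and generators $e_a$ of $L$. Write $\sigma=\xi_a\otimes e_a$, and set
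\[
s_a=\operatorname{div}_{\omega_a}(\xi_a)\,e_a\in H^0(U_a,L).
\]
We have $\iota_{\xi_a}\omega_a=g_{ab}\,\iota_{\xi_b}\omega_b$, where $(g_{ab})$ is a cocycle defining $M$. Taking exterior derivatives gives
\begin{equation}\label{e.cocycle}
s_a-s_b=\sigma(g_{ab})/g_{ab}.
\end{equation}
The two lemmas below both follow from this identity. The first is a case of Bott's vanishing theorem, and the second is an index formula of Camacho--Sad type.

\begin{lem}\label{lem.zero}
If $M$ is ample, every non-empty invariant closed subvariety contains a zero of $\sigma$.
\end{lem}

\begin{proof}
It suffices to treat a minimal non-empty invariant subvariety $W$. By Seidenberg's results, $W$ is irreducible and smooth, say of dimension $j$. Suppose that it contains no zero. Then $j\geqslant1$, and $\sigma$ gives a surjection $\Omega^1_W\to L|_W$, whose kernel $\mathcal E$ has rank $j-1$. By \eqref{e.cocycle}, the class $c=[d\log g_{ab}]\in H^1(W,\Omega^1_W)$ dies in $H^1(W,L)$, so it comes from $H^1(W,\mathcal E)$. Therefore $c^j$ comes from $H^j(W,\Lambda^j\mathcal E)=0$. But $c^j$ computes the degree $M^j\cdot W$, which is positive.
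\end{proof}

\begin{lem}\label{lem.degree}
Suppose that all zeros of $\sigma$ are independent. Let $C$ be a reduced invariant curve which has all $n$ coordinate axes as branches at every zero. Then $M\cdot C=\beta$, where
\[
\beta=\int_Xc_1(T_X-L^{-1})\,c_{n-1}(T_X-L^{-1})
\]
does not depend on $\sigma$.
\end{lem}

\begin{proof}
On the normalization $\widetilde C$, the section $\sigma$ gives a rational section of $T_{\widetilde C}\otimes L$ that is non-zero on each component. So $\theta_a=s_a/\sigma$ is a rational $1$-form, and $\theta_a-\theta_b=d\log g_{ab}$ by \eqref{e.cocycle}. Choose a generically non-zero rational section $(f_a)$ of $M$ on $\widetilde C$, with $f_a=g_{ab}f_b$. The forms $\theta_a-d\log f_a$ glue, so by the residue theorem $M\cdot C$ is the sum of the residues of the $\theta_a$.

Away from the zeros of $\sigma$, the curve $C$ is smooth and $\theta_a$ is regular. On the $z_i$-axis at a zero $p$ we have $\theta_a=(\tr_p+O(z_i))\,dz_i/(\lambda_iz_i)$. Thus
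\[
M\cdot C=\sum_p\tr_p\sum_{i=1}^n\frac1{\lambda_i}=\sum_p\frac{c_1(\lambda)\,c_{n-1}(\lambda)}{c_n(\lambda)},
\]
where $c_j(\lambda)$ is the $j$th elementary symmetric function of the eigenvalues at $p$. The Baum--Bott theorem \cite{BB} says that when all zeros are non-degenerate, $\sum_p\varphi(\lambda)/c_n(\lambda)=\int_X\varphi(T_X-L^{-1})$ for every homogeneous symmetric polynomial $\varphi$ of degree $n$. It applies after a finitely generated field of definition is embedded in $\C$, and the lemma follows.
\end{proof}

\section{The Galois action on zeros and eigenlines}\label{sect.galois}

We say that $V$ \emph{generates $1$-jets} if $V\otimes\kb\to(T_X\otimes L)\otimes\OO_p/\m_p^2$ is onto for every $p\in X(\kb)$. In this section $n=1$ is allowed.

\begin{prop}\label{prop.galois}
Suppose that $V$ generates $1$-jets. For $\sigma$ outside a thin subset of $V$:
\begin{enumerate}
\item[(a)] every zero of $\sigma$ is independent, so there are finitely many;
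\item[(b)] $\Gamma$ acts transitively on the tuples $(p,\ell_1,\dots,\ell_n)$, where $p$ is a zero and $\ell_1,\dots,\ell_n$ is an ordering of the eigenlines at $p$.
\end{enumerate}
\end{prop}

\begin{proof}
The incidence variety $Z=\{(\sigma,p):\sigma(p)=0\}$ is a vector bundle over $X$. It has dimension $\dim V$ and is proper over $V$. Consider the locus in $Z$ where the eigenvalues are non-zero, distinct, and have non-zero sum. It is open, and it is non-empty because $V$ generates $1$-jets. Its complement has smaller dimension, and so maps to a proper closed subset of $V$. Let $V^\circ$ be the complement of that subset. Over $V^\circ$, the morphism $Z\to V$ is finite \'etale.

Let $Y$ be the variety of tuples $(\sigma,p,\ell_1,\dots,\ell_n)$ such that $\sigma(p)=0$ and the $\ell_i$ are eigenlines spanning $T_pX$. For fixed $(p,\ell_1,\dots,\ell_n)$ these are $n^2$ independent linear conditions on $\sigma$. So $Y$ is a vector bundle over an open subset of the $n$-fold fibre power of $\PP(T_X)$, and is geometrically irreducible. Over $V^\circ$ it is an $S_n$-torsor over $Z$. Now (T1) gives (b) for all $\sigma\in V^\circ(k)$ outside a thin set.

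To deduce (a), fix a zero $p$ and choose $\xi$ over $k(p)$. By (b), the stabilizer of $p$ in $\Gamma$ induces every permutation of $\lambda_1,\dots,\lambda_n$. So the space of relations $\{a\in\Q^n:\sum a_i\lambda_i=0\}$ is $S_n$-stable. A non-zero stable subspace contains either $(1,\dots,1)$ or $(1,-1,0,\dots,0)$. Both are excluded by the definition of $V^\circ$.
\end{proof}

\section{Separatrices of large degree}\label{sect.sep}

In this section we work over $\kb$. Let $U$ be a smooth affine variety of dimension $n\geqslant2$ with \'etale coordinates $x_1,\dots,x_n$, and fix a finite-dimensional space of vector fields on $U$. A \emph{triple} $(\xi,p,w)$ consists of a field $\xi=\sum a_i\,\partial/\partial x_i$ in this space, a zero $p\in U$, and an eigenvector $w=(1,w_2,\dots,w_n)$ of the linear part at $p$. Let $\lambda$ be its eigenvalue, and let $\Lambda$ be the endomorphism of $T_pU/\langle w\rangle$ induced by the linear part. Put $\Delta_s=\det(\Lambda-s\lambda)$. The triple is \emph{non-resonant} if $\Delta_s\ne0$ for all integers $s\geqslant2$.

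A smooth formal curve tangent to $w$ can be written uniquely as
\[
\gamma(t)=x(p)+wt+\gamma_2t^2+\gamma_3t^3+\cdots,
\]
where each $\gamma_s$ has first coordinate $0$. It is invariant if and only if $a(\gamma)=a_1(\gamma)\gamma'$. For $s\geqslant 2$, the coefficient of $t^s$ in this equation reads
\begin{equation}\label{e.recursion}
(\Lambda-s\lambda)\gamma_s=P_s,
\end{equation}
where $P_s$ is a universal polynomial in $w,\gamma_2,\dots,\gamma_{s-1}$ and the Taylor coefficients of $\xi$ at $p$. So a non-resonant triple has exactly one such invariant curve, its \emph{separatrix}. It does not change when $\xi$ is multiplied by a unit. At an independent zero, every triple is non-resonant, and the separatrix is one of the axes of Lemma~\ref{lem.formal}.

We call a non-resonant triple \emph{transcendental} if $x_1$ and $x_2$ are algebraically independent on its separatrix.

\begin{lem}\label{lem.sep}
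Let $S$ be an irreducible variety of triples that contains a transcendental one, and let $e\geqslant1$. There is a dense open subset $S_e\subset S$ such that no non-zero polynomial in $x_1,x_2$ of degree $\leqslant e$ vanishes on the separatrix of a non-resonant triple in $S_e$.
\end{lem}

\begin{proof}
For the transcendental triple, the series $x_1(\gamma)^ix_2(\gamma)^j$ with $i+j\leqslant e$ are linearly independent. They remain so modulo $t^{r+1}$ for some $r$. By \eqref{e.recursion}, $\gamma_2,\dots,\gamma_r$ are regular functions on the open subset of $S$ where $\Delta_2\cdots\Delta_r\neq0$. Let $S_e$ be the part of this subset where the truncated series are linearly independent. It is open and non-empty.
\end{proof}

\section{Proof of Theorem~\ref{thm.main}}\label{sect.main}

\subsection*{The choice of $m_0$}
Choose $p_0\in X(\kb)$ and \'etale coordinates $x_1,\dots,x_n$ centred at $p_0$. Put
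\[
\xi_0=\sum_{i=1}^nx_i\frac{\partial}{\partial x_i}+x_1x_2\frac{\partial}{\partial x_2},\qquad w_0=(1,1,0,\dots,0).
\]
The linear part of $\xi_0$ is the identity, so $(\xi_0,p_0,w_0)$ is non-resonant. Its separatrix is $(t,te^t,0,\dots,0)$, so it is transcendental.

For all large $m$, the bundle $L=A^m$ has the following properties:
\begin{enumerate}
\item[(i)] $M$ is ample;
\item[(ii)] $V$ generates $1$-jets;
\item[(iii)] some element of $V\otimes\kb$ is represented near $p_0$ by $\xi_0$.
\end{enumerate}
Indeed, (ii) holds as soon as $T_X\otimes L$ is the product of a globally generated bundle and a very ample line bundle. For (iii), multiply $\xi_0$ by a section of $A^m$ that clears its poles and does not vanish at $p_0$. This defines $m_0$.

For $(\PP^n,\OO(1))$ all three hold whenever $m\geqslant1$. Here $M=\OO(m+n+1)$, the bundle $T(-1)$ is globally generated, and a polynomial vector field of degree $\leqslant m+1$ on $\A^n$ extends to a section of $T(m)$.

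\subsection*{The exceptional set}
Fix $m\geqslant m_0$. Let $U\subset X_\kb$ be an affine neighbourhood of $p_0$ on which the $x_i$ are \'etale coordinates and $L$ is trivial.

Choose an effective divisor $P$, disjoint from $U$, such that $x_1,x_2\in H^0(\OO(P))$. Choose a positive integer $c$ such that $cM-P$ is ample, and let $e=\max(c\beta,1)$. An irreducible curve $C$ that meets $U$ and has $M\cdot C\leqslant\beta$ satisfies $P\cdot C\leqslant e$. Hence some non-zero polynomial in $x_1,x_2$ of degree $\leqslant e$ vanishes on it.

Let $S$ be the variety of all triples $(\sigma,p,w)$ with $\sigma\in V\otimes\kb$ and $p\in U$. By (ii) it is a vector bundle of rank $\dim V-(2n-1)$ over $U\times\A^{n-1}$. So it is irreducible of dimension $\dim V$, and by (iii) Lemma~\ref{lem.sep} applies to it. Both $S\setminus S_e$ and $\{(\sigma,p)\in Z:p\notin U\}$ have dimension less than $\dim V$, so their images in $V$ are not dense. Let $\Theta\subset V$ consist of the $k$-points of these two images together with the thin set of Proposition~\ref{prop.galois}. Then $\Theta$ is thin.

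\subsection*{Conclusion of the proof}
(a) Let $\sigma\notin\Theta$, and suppose that $X_K$ has a non-trivial invariant subvariety. Choose one, $W_0$, of least dimension $j$. It contains a zero by Lemma~\ref{lem.zero}, so it is defined over $\kb$ by Lemma~\ref{lem.formal}(c). Let $W$ be the union of its $\Gamma$-conjugates. Then $W$ is invariant of pure dimension $j$, and it has a branch at some zero. By Proposition~\ref{prop.galois}(b), \emph{every} $j$-dimensional coordinate subspace at \emph{every} zero is a branch of $W$.

Suppose $j\geqslant2$. Since $j<n$, the $z_1$-axis at a zero lies in two different branches. By excellence, the singular locus of $W$ then has positive dimension. It is invariant and has dimension less than $j$, contrary to the choice of $j$.

So $j=1$, and Lemma~\ref{lem.degree} gives $M\cdot W=\beta$. Let $p$ be a zero of $\sigma$. It lies in $U$. The eigenlines span $T_pX$, so one of them is spanned by a vector $w$ with first coordinate $1$. The separatrix of $(\sigma,p,w)$ is a branch of a component $C$ of $W$, and $M\cdot C\leqslant\beta$. Hence a non-zero polynomial in $x_1,x_2$ of degree $\leqslant e$ vanishes on it. This is impossible, because $(\sigma,p,w)\in S_e$.

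(b) The pair $(X,A)$ and the data in (iii) are defined over a finitely generated subfield $k_0\subset k$ and its algebraic closure, respectively. Apply (a) over $k_0$ and use (T2). \qed

\section{Proof of Theorem~\ref{thm.ode}(a)}\label{sect.a}

Let $H\cong\PP^{n-1}$ be the hyperplane at infinity of $\A^n$. Write $v=\sum v_i\,\partial/\partial x_i$, and let $v^{\mathrm{top}}$ be its homogeneous part of degree $d$. On the chart of $\PP^n$ with coordinates $\tau=1/x_1$ and $u_i=x_i/x_1$ for $i\geqslant2$, the field $\xi=\tau^{d-1}v$ is regular:
\begin{equation}\label{e.chart}
\xi(\tau)=-\tau\tilde v_1,\qquad \xi(u_i)=\tilde v_i-u_i\tilde v_1,\qquad\text{where }\tilde v_i=\tau^dv_i(1/\tau,u/\tau).
\end{equation}
The other charts are similar. So $v$ defines a section of $T_{\PP^n}(d-1)$ tangent to $H$. Its restriction $\sigma_H\in H^0(H,T_H(d-1))$ is the image of $v^{\mathrm{top}}$ under the Euler sequence. In particular the linear map $v\mapsto\sigma_H$ is onto.

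If the zeros of $\sigma_H$ are non-degenerate, there are $e=1+d+\dots+d^{n-1}$ of them. At such a zero $q$, let $\lambda_1$ be the eigenvalue of $\xi$ normal to $H$, and let $\lambda_2,\dots,\lambda_n$ be the eigenvalues along $H$.

\begin{lem}\label{lem.conditions}
Every $v$ outside a thin subset of $V_{n,d}$ satisfies the following conditions.
\begin{enumerate}
\item[(C1)] $\sigma_H$ has no non-trivial invariant subvariety over any algebraically closed field containing $k$.
\item[(C2)] At every zero $q$ of $\sigma_H$, the numbers $\lambda_1,\dots,\lambda_n$ are linearly independent over $\Q$.
\item[(C3)] At every such $q$, the separatrix transverse to $H$ lies on no curve of degree $\leqslant e$ in $\PP^n_\kb$.
\item[(C4)] $v^{\mathrm{top}}$ vanishes only at the origin. The field $v$ has $d^n$ distinct zeros in $\A^n$, they do not lie in a hyperplane, and the divergence of $v$ takes distinct values at them.
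\end{enumerate}
\end{lem}

\begin{proof}
Condition (C1) is vacuous for $n=2$. For $n\geqslant3$ it follows from Theorem~\ref{thm.main}, applied to $H$ with $m=d-1$.

(C2) We may assume that $\sigma_H$ satisfies Proposition~\ref{prop.galois}. Put $\rho(q)=\lambda_1/(\lambda_2+\dots+\lambda_n)$. Let $g$ be a form of degree $d-1$. Adding $g\sum x_i\,\partial/\partial x_i$ to $v$ leaves $\sigma_H$ unchanged, and by \eqref{e.chart} it changes $\lambda_1$ by $-g(q)$. Since $d\geqslant2$, we can choose $g$ to vanish at one zero of $\sigma_H$ and not at another. Hence, for $v$ in a dense open set, $\rho$ does not take the same value at all zeros. As $\Gamma$ permutes the zeros transitively, no $\rho(q)$ is then rational.

Now suppose $\sum a_i\lambda_i=0$ with $a_i\in\Q$. The stabilizer of $q$ in $\Gamma$ fixes $\lambda_1$ and induces all permutations of $\lambda_2,\dots,\lambda_n$. Averaging the relation shows that $a_1\rho(q)\in\Q$, so $a_1=0$. The other $a_i$ vanish by Proposition~\ref{prop.galois}(a).

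(C3) For $v$ in a dense open set, all zeros of $\sigma_H$ lie in the chart \eqref{e.chart}. We apply Section~\ref{sect.sep} with the coordinates $\tau,u_2,\dots,u_n$. Let $S$ be the variety of triples $(\xi,q,w)$ with $q\in H$. For fixed $(q,w)$ it is defined by $2(n-1)$ linear conditions on $v$. These are independent: for $i\geqslant2$, the fields $x_1^d\,\partial/\partial x_i$ and $x_1^{d-1}\,\partial/\partial x_i$ give $\xi=\partial/\partial u_i$ and $\xi=\tau\,\partial/\partial u_i$. So $S$ is irreducible of dimension $\dim V_{n,d}$.

For $v=x_1^d\,\partial/\partial x_1+x_2\,\partial/\partial x_2$, the linear part of $\xi$ at the origin of the chart is minus the identity. The separatrix tangent to $(1,1,0,\dots,0)$ has
\[
u_2=\tau\exp\bigl(-\tau^{d-1}/(d-1)\bigr),
\]
so this triple is transcendental. By Lemma~\ref{lem.sep}, it suffices to discard the image of $S\setminus S_e$, which is not dense.

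(C4) This is an open condition. It holds for $v_i=c_i(x_i^d-1)$ with general $c_1,\dots,c_n$.
\end{proof}

From now on $v$ satisfies (C1)--(C4).

\begin{prop}\label{prop.prime}
Let $F\supset\kb$ be an algebraically closed field with a derivation $\delta$ vanishing on $k$. Every prime ideal of $F[x_1,\dots,x_n]$ that is stable under $v+\delta$ is zero or maximal.
\end{prop}

\begin{proof}
Suppose that such a prime defines a subvariety of dimension $j$ with $0<j<n$. Let $W$ be its closure in $\PP^n_F$. In the chart \eqref{e.chart}, the ideal of $W$ is stable under
\[
D=\tau^{d-1}(v+\delta)=\xi+\tau^{d-1}\delta,
\]
and similarly in the other charts. Since $d\geqslant2$, the term involving $\delta$ disappears modulo $\tau$. So $W\cap H$, which has pure dimension $j-1\leqslant n-2$, is $\sigma_H$-invariant. By (C1) we get $j=1$, and $W\cap H$ is a non-empty set of zeros of $\sigma_H$.

At each $q\in W\cap H$, condition (C2) lets us apply Lemma~\ref{lem.formal} with $h=\tau^{d-1}$. It shows that $W$ is defined over $\kb$, that $H$ is a coordinate hyperplane, and that the branches of $W$ are axes. No branch lies in $H$, because $W$ is irreducible and not contained in $H$. So the only branch is the separatrix transverse to $H$. It follows that $\deg W=\#(W\cap H)\leqslant e$, which contradicts (C3).
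\end{proof}

To deduce Theorem~\ref{thm.ode}(a), replace $E$ and $F$ by their algebraic closures. The kernel of the evaluation map $F[x]\to E$ at a solution $y$ is a prime ideal stable under $v+\delta$, so Proposition~\ref{prop.prime} applies. \qed

\section{Proof of Theorem~\ref{thm.ode}(b)}\label{sect.b}

A solution $y$ with $\delta y\neq0$ is not algebraic over $K$, so by (a) it has transcendence degree $n$ over $K$. By (a) and induction, it is therefore enough to prove the following.

\begin{prop}\label{prop.algebraic}
Let $y_1,\dots,y_r$ be solutions whose coordinates are algebraically independent over $K$. Let $y$ be a solution with $\delta y\ne0$ that is algebraic over $F=K(y_1,\dots,y_r)$. Then $y$ is one of the $y_i$.
\end{prop}

The main step is to show that $y$ is a polynomial in the $y_i$. Put $R=K[y_1,\dots,y_r]$. This is a polynomial ring in $rn$ variables, and it is stable under $\delta$.

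\begin{lem}\label{lem.poly}
The coordinates of $y$ lie in $R$.
\end{lem}

\begin{proof}
Let $f\in R$ be irreducible. The ideal $(f)$ is not $\delta$-stable. Otherwise the fraction field of $R/(f)$ would be generated by $r$ solutions, and by (a) its transcendence degree $rn-1$ would be a multiple of $n$.

Let $\kappa$ be an algebraic closure of that fraction field. The Taylor map
\[
R_{(f)}\longrightarrow\kappa[[t]],\qquad g\longmapsto\sum_{j\geqslant0}(\delta^jg\bmod f)\,\frac{t^j}{j!}
\]
is a local homomorphism that carries $\delta$ to $d/dt$. It sends $f$ to a uniformizer, since $\delta f\notin(f)$. Let $\nu$ be any extension of the $f$-adic valuation to $F(y)$. It is induced by an embedding of $F(y)$ in the field of Puiseux series over $\kappa$ that extends the Taylor map. Derivations extend uniquely to algebraic extensions, so $y$ becomes a Puiseux solution $y(t)$ of $y'=v(y)$.

\smallskip
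\textbf{Claim.} The series $y(t)$ has no pole.

\smallskip
Suppose that it has one. After renumbering the coordinates, $y(t)$ is given in the chart \eqref{e.chart} by a series $\gamma(t)=(\tau(t),u(t))$ without poles, with $\tau(0)=0$ and $\tau^{d-1}\gamma'=\xi(\gamma)$. The first component of this equation is $\tau^{d-1}\tau'/\tau=-\tilde v_1(\gamma)$, which shows that $b=\tau^{d-1}/t$ has no pole. Hence $\xi(\gamma)=b\cdot t\gamma'$ vanishes at $t=0$. So $q=\gamma(0)$ is a zero of $\sigma_H$.

Let $z_1,\dots,z_n$ be the coordinates of Lemma~\ref{lem.formal} at $q$, and put $\zeta_i=z_i(\gamma)$. Then $b\cdot t\zeta_i'=\lambda_i\zeta_i$. If $\zeta_i\neq0$, this gives $\lambda_i=b(0)\operatorname{ord}_t\zeta_i$. The orders are rational, so by (C2) exactly one of the $\zeta_i$, say $\zeta$, is non-zero. Thus $K(y)\subset K((\zeta))$, and the residue field of $\nu$ on $K(y)$ is $K$. The residue field of $\nu$ on $F(y)$ then has transcendence degree over $K$ at most
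\[
\operatorname{trdeg}\bigl(F(y)/K(y)\bigr)=rn-n.
\]
But it contains $R/(f)$, which has transcendence degree $rn-1$. As $n\geqslant2$, this is a contradiction, and the claim is proved.

\smallskip
Next, $y(t)$ involves only integer powers of $t$. For if $a>0$ were the least non-integer exponent occurring in it, then $t^{a-1}$ would occur in $y'$ but not in $v(y)$. So $F(y)\subset\kappa((t))$, and $\nu$ is unramified over $F$.

This holds for all $f$ and $\nu$. By purity of the branch locus, the normalization of $R$ in $F(y)$ is \'etale over $R$. Affine space over $K$ is simply connected, so $F(y)=F$. By the claim, $y$ has no poles, and so its coordinates lie in $R$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.algebraic}]
By Lemma~\ref{lem.poly}, $y=\Phi(y_1,\dots,y_r)$ for a non-constant polynomial map $\Phi$. Applying $\delta$ gives the polynomial identity
\begin{equation}\label{e.phi}
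\sum_{i=1}^r\frac{\partial\Phi}{\partial y_i}\,v(y_i)=v(\Phi).
\end{equation}
Let $s=\deg\Phi$. The left side has degree at most $s+d-1$. The right side has degree $sd$, because $v^{\mathrm{top}}$ vanishes only at the origin. So $s=1$, and $\Phi=\sum A_iy_i+c$ with constant matrices $A_i$.

Substitute a zero of $v$ for all arguments but the $i$th. By \eqref{e.phi}, the resulting affine map $\varphi_i$ satisfies $A_iv(x)=v(\varphi_i(x))$. Its image is therefore a $v$-invariant affine subspace. By Proposition~\ref{prop.prime} with $\delta=0$, each $A_i$ is zero or invertible.

Suppose that $A_i$ and $A_j$ are invertible, with $i\ne j$. The terms of degree $d$ in \eqref{e.phi} give
\[
v^{\mathrm{top}}(A_ix+A_jx')=v^{\mathrm{top}}(A_ix)+v^{\mathrm{top}}(A_jx').
\]
So $v^{\mathrm{top}}$ is additive, which is absurd for $d\geqslant2$. Hence $y=\varphi_i(y_i)$ for one index $i$, and $\varphi_i$ is an affine automorphism preserving $v$. It permutes the zeros of $v$ and preserves the divergence. By (C4) it fixes every zero, and so it is the identity.
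\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.count}]
By (T3), we need only consider $v$ satisfying Theorem~\ref{thm.ode} over $\Q$. Take $K=\C$, and let $E$ be the field of meromorphic functions on the disc. Let $y_1,\dots,y_r$ be distinct non-constant solutions. If they were dependent over $\C(t)$, then by (a) some $y_i$ would be algebraic over $\C(t,y_1,\dots,y_{i-1})$. The transcendence degree of $\C(y_1,\dots,y_i)$ over $\C$ would then be at most $1+(i-1)n<in$, contrary to (b).
\end{proof}

\end{document}
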